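\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\wP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bb}{\mathbf b}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\allowdisplaybreaks

\begin{document}
\title{Homogenization of the stochastic heat equation\\ with a stationary ergodic noise coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
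We study the stochastic heat equation on the real line
\[
\partial_tu^\eps=\tfrac12\partial_x^2u^\eps+\sigma\Big(\frac t{\eps^4},\frac x{\eps^2},\frac{u^\eps}\eps\Big)\dot W .
\]
Here $\dot W$ is space-time white noise, and $\sigma$ is a stationary ergodic random field which is Lipschitz continuous, bounded and bounded away from zero.

We prove that, for almost every realization of $\sigma$, the solution converges in law as $\eps\to0$ to the solution of
\[
\partial_tU=\tfrac12\partial_x^2U+\sqrt\chi\,\dot W
\]
with a deterministic constant $\chi>0$. No smallness or mixing condition is imposed. This extends the theorem of Papanicolaou and Varadhan on driftless diffusions in random environment to an infinite-dimensional equation. In general, $\chi$ is neither the arithmetic nor the harmonic mean of $\sigma^2$.
\end{abstract}

\noindent
{\small\textsl{2020 MSC:} Primary: 60H15, 35B27; Secondary: 60K37, 60F17.\\[2mm]
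\textsl{Key words and phrases:} Stochastic homogenization, stochastic heat equation, random environment, Edwards--Wilkinson equation, coupling, occupation measure.}

\section{Introduction}
This paper is about homogenization for a stochastic partial differential equation (SPDE) whose noise coefficient oscillates rapidly as a function of the solution. For ordinary stochastic differential equations the subject is classical. If $\sigma$ is a uniformly elliptic, stationary ergodic matrix field, then for almost every $\sigma$ the solution of
\begin{equation}\label{sde}
dX^\eps_t=\sigma(X^\eps_t/\eps)\,dB_t
\end{equation}
converges in law to a Brownian motion with deterministic covariance. This is due to Papanicolaou and Varadhan \cite{PV}; see \cite{Fre} for periodic coefficients and \cite{Law}, \cite{GZ}, \cite{DGR} for balanced random walks.

Much less is available for SPDEs. The closest result known to us is the central limit theorem of Xu \cite{Xu}. It concerns a stochastic heat equation on the unit interval with additive noise and a stationary ergodic nonlinear term, and it holds in the $L^1$ sense with respect to the environment. On a fixed interval only the spatial mean of the solution is a slow variable. On the real line there are slow variables on all scales.

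We consider the equation
\begin{equation}\label{micro}
\partial_tu=\tfrac12\partial_x^2u+\sigma(t,x,u)\,\dot W,\qquad t>0,\ x\in\R,
\end{equation}
where $\dot W$ is space-time white noise and $\sigma$ is a stationary ergodic random field on $\R^3$. It describes an elastic string in a medium whose temperature varies from place to place. The rescaled field $u^\eps(t,x)=\eps u(\eps^{-4}t,\eps^{-2}x)$ satisfies, with another white noise,
\begin{equation}\label{macro}
\partial_tu^\eps=\tfrac12\partial_x^2u^\eps+\sigma(\eps^{-4}t,\eps^{-2}x,\eps^{-1}u^\eps)\,\dot W .
\end{equation}
The problem is to decide whether \eqref{macro} has a limit as $\eps\to0$. To our knowledge this has been open even if $\sigma$ is a smooth periodic function of $u$ alone.

We solve the problem for every uniformly elliptic, Lipschitz continuous, stationary ergodic field $\sigma$. For almost every realization, $u^\eps$ converges in law to the solution of the Edwards--Wilkinson equation
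\begin{equation}\label{EW}
\partial_tU=\tfrac12\partial_x^2U+\sqrt\chi\,\dot W ,
\end{equation}
and the effective variance $\chi$ is deterministic (Theorem~\ref{main}). The ratio $\sup\sigma/\inf\sigma$ may be arbitrarily large.

Edwards--Wilkinson limits for nonlinear stochastic heat equations have been obtained by Gu and Li \cite{GL} in dimensions $d\ge3$ for a small coupling constant, and by Dunlap and Graham \cite{DG} in dimension two for logarithmically attenuated, subcritical noise. There the noise is weak and the solution at a given point stays of order one. In \eqref{micro} it grows like $t^{1/4}$ and explores an unbounded part of the environment.

As in \cite{PV}, we look at the environment from the current position of the solution. The finite-dimensional proof uses two facts which are not at hand for \eqref{micro}. One is the Aleksandrov--Krylov estimate \cite{Kry}, which prevents the solution from concentrating on atypical parts of the environment. It does not apply directly because $t\mapsto u(t,x)$ is not a semimartingale. The other is that the environment seen from the particle is a Markov process. For a string one must also record its shape, and no invariant measure for the shape is known.

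In place of the first fact we prove an entropy bound for the occupation measure (Theorem~\ref{occ}). We fix the terminal time and apply It\^o's formula to the resulting martingale. This device comes from weak error analysis, see Debussche and Printems \cite{DP} and, for jump noise, Lindner and Schilling \cite{LS}. The reference variance is taken to be the conditional variance, as in the decomposition formula of Al\`os \cite{Alos}. To dispose of the shape we use a variant of Mueller's coupling \cite{Mue}. It shows that the mean quadratic variation is a Lipschitz function of the initial profile, with a constant depending only on the ellipticity bounds (Lemma~\ref{lip}).

Let us also compare the result with the one-dimensional case of \eqref{sde}. There a time change identifies the effective variance as the harmonic mean of $\sigma^2$. This formula fails for \eqref{macro}, although $u$ is scalar. In Appendix~\ref{AppB} we expand $\chi$ for $\sigma^2=1+\delta\cos u$ and find that, for small $\delta$, it lies strictly between the harmonic and the arithmetic mean.

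\section{Random environment}
Fix $0<\lambda\le\Lambda<\infty$. Let $\cS$ be the set of all Lipschitz continuous functions $\sigma:\R^3\to[\lambda,\Lambda]$. Points of $\R^3$ are written as $\bb=(q,c)=(t,x,c)$, where $c$ is the height. For $\bb\in\R^3$ and $r>0$ put
\[
\tau_\bb\sigma:=\sigma(\bb+\cdot\,),\qquad \Theta_r(t,x,c):=(r^2t,rx,\sqrt r\,c),\qquad \sigma_r:=\sigma\circ\Theta_r .
\]
Then $\tau_\bb(\sigma_r)=(\tau_{\Theta_r\bb}\sigma)_r$, and the coefficient in \eqref{macro} is $\sigma_L$ with $L=\eps^{-2}$.

Let $\cS_K\subset\cS$ consist of the functions with Lipschitz constant at most $K$. It is a compact metrizable space under locally uniform convergence. A \emph{stationary ergodic environment} is a Borel probability measure $\bP$ on some $\cS_K$ which is invariant and ergodic under the group $(\tau_\bb)_{\bb\in\R^3}$. We write $\bE$ for the corresponding expectation. The symbols $\wP$ and $\E$ refer to the noise.

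\begin{ex}\label{ap}
Let $\sigma\in\cS$ be periodic, or almost periodic in the sense of Bohr. The uniform closure of $\{\tau_\bb\sigma:\bb\in\R^3\}$ is compact and carries a unique invariant probability measure $\bP$, which is ergodic. The function $\sigma$ may depend on the height only.
\end{ex}

\begin{ex}
Let $\Pi$ be a homogeneous Poisson point process in the plane and let $F:\R\to[\lambda,\Lambda]$ be Lipschitz continuous. Then $\sigma(t,x,c)=F(\operatorname{dist}((x,c),\Pi))$ is a stationary ergodic environment which does not depend on time.
\end{ex}

\section{Notation, assumptions and preliminary results}
Let $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$ and $S_th=p_t*h$. For $q=(t,x)$ and $q'=(t',x')$ set
\[
k_q(q'):=\one_{\{0\le t'<t\}}\,p_{t-t'}(x-x'),\qquad v(t):=\int k_q(q')^2\,dq'=\sqrt{t/\pi}.
\]
Thus $\int p_t(x)^2dx=v'(t)$. We write $Q_T=(0,T]\times[-T,T]$, and $|E|$ for the Lebesgue measure of a set $E$. Constants $C$ depend only on $\lambda$, $\Lambda$ and the parameters shown as subscripts. In particular, they never depend on the Lipschitz constant of $\sigma$.

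Let $\cX$ be the space of continuous functions on $\R$ of at most linear growth. We put $\omega(x)=e^{-|x|}$ and
\[
\|h\|:=\int_\R|h(x)|\,\omega(x)\,dx .
\]
Since $S_t\omega\le2e^{t/2}\omega$, we have $\|S_th\|\le C\|h\|$ for $t\le1$.

For $\sigma\in\cS$ and $h\in\cX$, the equation
\begin{equation}\label{mild}
u(q)=S_th(x)+\int k_q(q')\,\sigma(q',u(q'))\,W(dq')
\end{equation}
has a unique continuous solution $u=u^{\sigma,h}$, see \cite{Wal}, \cite{Shi}. It is adapted to the augmented filtration $(\cF_t)$ of $W$, it is unique in law, and $(u(t,\cdot))_{t\ge0}$ is a Markov process in $\cX$. By the Burkholder--Davis--Gundy inequality, $w(q):=u(q)-S_th(x)$ satisfies
\begin{equation}\label{mom}
\E|w(q)-w(q')|^n\le C_n\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)^n,\qquad n\ge1,\ t,t'\ge0 .
\end{equation}
We also need the following case of \cite[Theorem 2.3]{Shi}. Let $\Sigma(t,x,z)$ be a bounded predictable random function which is continuous in $(x,z)$, is Lipschitz in $z$ with a deterministic constant, and vanishes at $z=0$. Then
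\begin{equation}\label{pos}
\partial_tz=\tfrac12\partial_x^2z+\Sigma(t,x,z)\dot W,\quad 0\le z(0,\cdot)\in\cX\qquad\Longrightarrow\qquad z\ge0\ \text{ a.s.}
\end{equation}

Given a solution $u=u^{\sigma,h}$, we write $a(q):=\sigma(q,u(q))^2$. For a rectangle $B$ we denote by $a(B)$ the average of $a$ over $B$. The central quantity of the paper is
\[
m(\sigma,h):=\E\,a([0,1]^2)\in[\lambda^2,\Lambda^2].
\]
Gronwall's lemma, applied to $\sup_x\omega(x)\E|u^{\sigma,h}(t,x)-u^{\sigma',h}(t,x)|^2$, shows that $m(\cdot,h)$ is continuous on every $\cS_K$.

For $r>0$, the rescaled profile of $u$ at $q=(t,x)$ is
\[
H_{q,r}(y):=r^{-1/2}\big(u(t,x+ry)-u(q)\big).
\]
By the Markov property and the scaling of white noise, conditionally on $\cF_t$,
\begin{equation}\label{scal}
(s,y)\mapsto r^{-1/2}\big(u(t+r^2s,x+ry)-u(q)\big)\quad\text{has the law of}\quad u^{\sigma',h'},
\end{equation}
where $\sigma'=(\tau_{(q,u(q))}\sigma)_r$ and $h'=H_{q,r}$.

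For $A\ge1$ let $\cK_A$ be the set of all $g\in\cX$ such that
\[
|g(x)|\le A(1+|x|),\qquad |g(x)-g(x')|\le A(1+|x|)\,|x-x'|^{1/4}\quad\text{for }|x-x'|\le1 .
\]
This set is compact for $\|\cdot\|$. For $g\in\cK_A$, $|y|\le1$ and $0\le\theta\le1$ we have
\begin{equation}\label{KA}
\|g(\cdot+y)-g\|\le CA|y|^{1/4},\qquad \|S_\theta g-g\|\le CA\theta^{1/8}.
\end{equation}

\begin{lem}\label{prof}
Let $\sigma\in\cS$ and $A\ge2$. Then $\wP(H_{q,r}\notin\cK_A)\le C/A$ for all $q$ and $r$ if $h=0$. For general $h\in\cX$ the same holds for $t>0$ and $r\le r_0(q,h)$.
\end{lem}

\begin{proof}
Let $H$ be the rescaled profile of $w$, and let $\xi_n$ be its $1/4$-H\"older seminorm on $[n-2,n+2]$. By \eqref{mom} and Kolmogorov's criterion, $\E\xi_n^8\le C$ and $\E|H(n)|^8\le Cn^4$. Markov's inequality and a union bound over $n\in\mathbb Z$ give $\wP(H\notin\cK_{A/2})\le CA^{-8}$.

For $t>0$, the function $S_th$ and its derivative grow at most linearly. Treating $r|y|\le1$ and $r|y|>1$ separately, we see that the rescaled profile of $S_th$ lies in $\cK_1$ for small $r$.
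\end{proof}

\section{Dependence on the initial profile}
The three lemmas of this section hold uniformly in $\sigma\in\cS$. They can therefore be applied on every scale.

\begin{lem}\label{lip}
For all $\sigma\in\cS$ and $h,h'\in\cX$,
\[
|m(\sigma,h)-m(\sigma,h')|\le C\|h-h'\| .
\]
\end{lem}

\begin{proof}
Comparing both profiles with $\max(h,h')$, we may assume that $h\ge h'$. Let $W_1,W_2$ be independent white noises, let $\delta>0$, and put $\vartheta(z)=\frac\pi2\min(|z|/\delta,1)$. Let $u'$ solve \eqref{mild} with data $h'$ and $W_1$. Let $u$ solve the Lipschitz equation
\[
\partial_tu=\tfrac12\partial_x^2u+\sigma(q,u)\big(\cos\vartheta(u-u')\,\dot W_1+\sin\vartheta(u-u')\,\dot W_2\big),\qquad u(0,\cdot)=h .
\]
The expression in brackets is a white noise by L\'evy's characterization. Hence $u$ has the law of $u^{\sigma,h}$.

In the same way, $z=u-u'$ solves the equation in \eqref{pos}, for a suitable white noise, where $\Sigma(q,z)$ is the length of the vector
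\[
\big(\sigma(q,u'(q)+z)\cos\vartheta(z)-\sigma(q,u'(q)),\ \ \sigma(q,u'(q)+z)\sin\vartheta(z)\big).
\]
Therefore $z\ge0$. Moreover, $\Sigma(q,z)\ge\lambda$ for $z\ge\delta$.

The process $N_t=\int z(t,x)\,S_{1-t}\omega(x)\,dx$, $t\in[0,1]$, is a nonnegative continuous martingale with $N_0\le C\|h-h'\|$. Its bracket is bounded and satisfies
\[
\langle N\rangle_1=\int_0^1\!\!\int(S_{1-t}\omega(x))^2\,\Sigma(q,z(q))^2\,dx\,dt\ \ge\ 2c_0\phi,
\qquad \phi:=\big|\{q\in[0,1]^2:z(q)\ge\delta\}\big| ,
\]
with $c_0=c_0(\lambda)>0$. Since $\exp(-N-\frac12\langle N\rangle)$ is a martingale and $0\le\phi\le1$,
\[
1-N_0\le e^{-N_0}=\E e^{-N_1-\langle N\rangle_1/2}\le\E e^{-c_0\phi}\le1-(1-e^{-c_0})\,\E\phi .
\]
Thus $\E\phi\le C\|h-h'\|$. If $K$ is the Lipschitz constant of $\sigma$, it follows that
\[
|m(\sigma,h)-m(\sigma,h')|\le\Lambda^2\,\E\phi+2\Lambda K\delta\le C\|h-h'\|+2\Lambda K\delta .
\]
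Now let $\delta\to0$.
\end{proof}

\begin{lem}\label{shift}
For all $\sigma\in\cS$, $g\in\cK_A$ and $|\bb|\le1$,
\[
|m(\tau_\bb\sigma,g)-m(\sigma,g)|\le CA|\bb|^{1/8}.
\]
\end{lem}

\begin{proof}
Since $\sigma$ is arbitrary, we may treat the three coordinates separately and assume that the time shift is nonnegative. We have
\begin{alignat*}{2}
m(\tau_{(0,0,c)}\sigma,g)&=m(\sigma,g+c),\\
m(\tau_{(0,y,0)}\sigma,g)&=\E\,a([0,1]\times[y,1+y])&\qquad&\text{for }u=u^{\sigma,g(\cdot-y)},\\
\E\,m(\tau_{(s,0,0)}\sigma,u(s,\cdot))&=\E\,a([s,1+s]\times[0,1])&&\text{for }u=u^{\sigma,g}.
\end{alignat*}
Replacing the rectangles by $[0,1]^2$ costs at most $\Lambda^2|y|$ and $\Lambda^2s$, respectively. By \eqref{mom} and \eqref{KA}, $\E\|u(s,\cdot)-g\|\le CAs^{1/8}$ in the last line. The claim now follows from Lemma~\ref{lip} and \eqref{KA}.
\end{proof}

The next lemma says that if the average of $a$ concentrates at some value for one initial profile, then $m(\sigma,g)$ is close to this value for every profile $g$.

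\begin{lem}\label{supp}
For all $A\ge1$ and $\eta>0$ there are $\theta\in(0,1)$ and $\kappa>0$ with the following property. If $\sigma\in\cS$, $h\in\cK_A$, $u=u^{\sigma,h}$ and $\mu\in\R$, then
\[
\sup_{g\in\cK_A}|m(\sigma,g)-\mu|\le\eta+\kappa^{-1}\,\E\big|a([\theta,1+\theta]\times[0,1])-\mu\big| .
\]
\end{lem}

\begin{proof}
We use the usual Girsanov argument for support theorems. Fix $g\in\cK_A$ and put $\varphi=\one_{[-R,R]}(g-h)$. For $t\le\theta$ let $f(q)=\theta^{-1}S_t\varphi(x)/\sigma(q,u(q))$, and let $f=0$ for $t>\theta$. Then
\[
\int f^2\,dq\le\frac{8RA^2(1+R)^2}{\lambda^2\theta}=:c_1 .
\]
Let $\tilde\wP$ have the density $D=\exp(\int f\,dW-\frac12\int f^2dq)$, so that $\E D^2\le e^{c_1}$. Under $\tilde\wP$, the function $u(\theta,\cdot)$ is the sum of $S_\theta(h+\varphi)$ and a stochastic convolution with integrand bounded by $\Lambda$. Since $h+\varphi=g$ on $[-R,R]$,
\[
\tilde\E\|u(\theta,\cdot)-g\|\le CA\big(e^{-R/2}+\theta^{1/8}\big).
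\]
Given $\eta'>0$, choose $R$ and $\theta$ such that the right-hand side and $A\theta^{1/8}$ are at most $\eta'/2$. The event $\Omega'=\{\|u(\theta,\cdot)-g\|\le\eta'\}$ then has $\tilde\wP(\Omega')\ge\frac12$. By the Cauchy--Schwarz inequality, $\wP(\Omega')\ge\frac14e^{-c_1}=:\kappa$.

On $\Omega'$, Lemmas~\ref{lip} and~\ref{shift} give $|m(\tau_{(\theta,0,0)}\sigma,u(\theta,\cdot))-m(\sigma,g)|\le C\eta'$. Conditioning on $\cF_\theta$, we obtain
\[
\E\big|a([\theta,1+\theta]\times[0,1])-\mu\big|\ge\E\big|m(\tau_{(\theta,0,0)}\sigma,u(\theta,\cdot))-\mu\big|\ge\kappa\big(|m(\sigma,g)-\mu|-C\eta'\big).
\]
It remains to take $\eta'=\eta/C$.
\end{proof}

\section{Error expansion and occupation estimate}
We now compare the law of $u(q)$ with a Gaussian law and deduce that the solution spends little time in small sets. The objects needed for this are collected first.

\bigskip\noindent
{\bf Setting:}
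\begin{itemize}
\item $\sigma\in\cS$ and $h\in\cX$ are fixed, $u=u^{\sigma,h}$, and $q=(t,x)$ with $t>0$.
\item For $s\ge0$ we consider the continuous martingales
\[
Y_s:=\E[u(q)\,|\,\cF_s]=S_th(x)+\int_{\{t'\le s\}}k_q(q')\,\sigma(q',u(q'))\,W(dq'),\qquad M_s:=\E\big[\langle Y\rangle_t\,\big|\,\cF_s\big].
\]
\item The conditional variance of $u(q)$ given $\cF_s$ is $V_s:=M_s-\langle Y\rangle_s$. It satisfies
\begin{equation}\label{V}
\lambda^2v(t-s)\le V_s\le\Lambda^2v(t-s),\qquad 0\le s\le t .
\end{equation}
\item We put $\cE(q):=\E\int_0^t(t-s)^{-1}d\langle M\rangle_s$.
\end{itemize}

Let $f$ be smooth and bounded together with all its derivatives. Let $\Psi(Y,V)=\E f(Y+\sqrt V\xi)$, where $\xi$ is standard normal, so that $\partial_V\Psi=\frac12\partial_Y^2\Psi$. In It\^o's formula for $\Psi(Y_s,V_s)$ the terms containing $d\langle Y\rangle$ cancel. Since $Y_t=u(q)$ and $V_t=0$, we get the error expansion
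\begin{equation}\label{exp}
\E f(u(q))-\Psi(Y_0,V_0)=\frac12\,\E\int_0^t\partial_Y^3\Psi(Y_s,V_s)\,d\langle Y,M\rangle_s+\frac18\,\E\int_0^t\partial_Y^4\Psi(Y_s,V_s)\,d\langle M\rangle_s ;
\end{equation}
compare \cite{Alos}. The size of the error is governed by $\cE(q)$. On average this quantity is bounded:
\begin{equation}\label{energy}
\int_{Q_T}\cE(q)\,dq\le C_T .
\end{equation}
The proof of \eqref{energy} is postponed to Appendix~\ref{AppA}.

\begin{thm}\label{occ}
Let $T\ge1$, $\sigma\in\cS$, $h\in\cX$ and $u=u^{\sigma,h}$. For every Borel set $E\subset Q_T\times\R$ and every $\alpha>0$,
\[
\int_{Q_T}\wP\big((q,u(q))\in E\big)\,dq\le\frac{C_T+e^\alpha|E|}\alpha .
\]
\end{thm}

\begin{proof}
Fix $q$. For $c\in\R$ and $y>0$ put $\zeta=c+iy$, and let
\[
\rho(c,y):=\frac1\pi\,\E\frac y{(u(q)-c)^2+y^2}=\frac1\pi\operatorname{Im}\E\frac1{u(q)-\zeta}
\]
be the Poisson extension of the law of $u(q)$. It is harmonic, and $\rho(\cdot,y)$ is a probability density bounded by $1/(\pi y)$. Moreover,
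\begin{equation}\label{grad}
|\nabla\rho|=\frac1\pi\big|\E(u(q)-\zeta)^{-2}\big|\le\frac\rho y .
\end{equation}
We bound the entropy of $\rho(\cdot,y)$ in several steps.

\begin{itemize}
\item[(i)] Take $f(u)=(u-\zeta)^{-2}$ in \eqref{exp} and let $R=|Y-c|+y+\sqrt V$. We claim that
\begin{equation}\label{psi}
|\partial_Y^n\Psi(Y,V)|\le C_nR^{-2-n},\qquad n\ge0 .
\end{equation}
The pole of $f$ lies in the upper half-plane, so we may shift the contour of the Gaussian integral from $\xi$ to $\xi-i$. This multiplies the modulus of the Gaussian density by $e^{1/2}$. Hence
\[
|\partial_Y^n\Psi|\le e^{1/2}(n+1)!\;\E|X|^{-2-n},\qquad X=Y-c+\sqrt V\xi-i(y+\sqrt V).
\]
Since $R\le(2+|\xi|)|X|$, the claim follows.

\item[(ii)] Put $R_s=|Y_s-c|+y+\sqrt{V_s}$. By \eqref{exp} and \eqref{psi}, $|\nabla\rho|\le C(J_1+J_2)$, where
\[
J_1=\E\int_0^tR_s^{-5}\,|d\langle Y,M\rangle_s|,\qquad J_2=R_0^{-2}+\E\int_0^tR_s^{-6}\,d\langle M\rangle_s .
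\]
If $J_1\le J_2$ we use \eqref{grad} for one factor of $|\nabla\rho|^2$. In either case we find
\begin{equation}\label{split}
\frac{y|\nabla\rho|^2}\rho\le C\Big(\frac{yJ_1^2}\rho+J_2\Big).
\end{equation}

\item[(iii)] By Jensen's inequality,
\[
\E\Big[\frac1{(u(q)-c)^2+y^2}\,\Big|\,\cF_s\Big]\ge\frac1{(Y_s-c)^2+V_s+y^2}\ge R_s^{-2}.
\]
Thus $\E R_s^{-2}\le\pi\rho/y$. Using \eqref{V} and $d\langle Y\rangle_s\le\Lambda^2v'(t-s)\,ds$, we get
\[
\E\int_0^tR_s^{-9/2}d\langle Y\rangle_s\le\frac{C\rho}y\int_0^\infty(y+\lambda\sqrt v)^{-5/2}\,dv=C\rho\,y^{-3/2}.
\]
The Kunita--Watanabe inequality now yields
\[
\frac{yJ_1^2}\rho\le Cy^{-1/2}\,\E\int_0^tR_s^{-11/2}\,d\langle M\rangle_s .
\]

\item[(iv)] By direct integration,
\[
\int_0^\infty\!\!\int_\R\big(y^{-1/2}R^{-11/2}+R^{-6}\big)\,dc\,dy=\frac C{V^2},\qquad
\int_0^1\!\!\int_\R R^{-2}\,dc\,dy=2\log\Big(1+\frac1{\sqrt V}\Big).
\]
Together with \eqref{V}, \eqref{split} and (iii), this gives
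\begin{equation}\label{fisher}
\int_0^1\!\!\int_\R\frac{y|\nabla\rho|^2}\rho\,dc\,dy\le C\,\cE^*(q),\qquad \cE^*(q):=\cE(q)+\log(3+1/t).
\end{equation}

\item[(v)] Let $\Phi(r)=(1+r)\log(1+r)-r$ and $I(y)=\int\Phi(\rho(c,y))\,dc$. Since $\rho$ is harmonic, we have the Hardy--Stein type identity
\[
I''(y)=\int\Delta\Phi(\rho)\,dc=\int\frac{|\nabla\rho|^2}{1+\rho}\,dc .
\]
From $\Phi(r)\le r^2/2$, $\Phi'(r)\le r$ and \eqref{grad} we get $I(1)\le1$ and $|I'(1)|\le1$. Taylor's formula and \eqref{fisher} show that, for $0<y_0<1$,
\[
I(y_0)=I(1)-(1-y_0)I'(1)+\int_{y_0}^1(y-y_0)I''(y)\,dy\le C\,\cE^*(q).
\]
\end{itemize}

Young's inequality $\alpha r\le\Phi(r)+e^\alpha$ gives $\alpha\int_F\rho(c,y_0)\,dc\le C\cE^*(q)+e^\alpha|F|$ for every open set $F\subset\R$. As $y_0\to0$, the measures $\rho(c,y_0)\,dc$ converge weakly to the law of $u(q)$. Therefore
\[
\alpha\,\wP(u(q)\in F)\le C\cE^*(q)+e^\alpha|F| .
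\]
By outer regularity this holds for all Borel sets $F$. We apply it to the sections of $E$, integrate over $q\in Q_T$ and use \eqref{energy}.
\end{proof}

\section{Convergence to the homogenized equation}
We first construct the effective variance and then prove the main theorem. Both statements are made under the following conditions.

\bigskip\noindent
{\bf Assumptions:}
\begin{itemize}
\item The coefficient takes values in $[\lambda,\Lambda]$, where $0<\lambda\le\Lambda<\infty$, and has Lipschitz constant at most $K<\infty$.
\item Its law $\bP$ is invariant and ergodic under the shifts of $\R^3$.
\end{itemize}

\begin{prop}\label{chi}
There is a constant $\chi\in[\lambda^2,\Lambda^2]$ such that, for every $A\ge1$, the functions
\[
G_{\ell,A}(\sigma):=\sup_{g\in\cK_A}|m(\sigma_\ell,g)-\chi|
\]
satisfy $\bE G_{\ell,A}\to0$ as $\ell\to\infty$.
\end{prop}

\begin{proof}
For $1\le\ell\le\ell'$ put
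\[
F^A_{\ell,\ell'}(\sigma):=\sup_{g,g'\in\cK_A}|m(\sigma_\ell,g)-m(\sigma_{\ell'},g')| .
\]
This function is continuous on $\cS_K$, by Lemma~\ref{lip} and the compactness of $\cK_A$. The same is true of $G_{\ell,A}$.

Choose $\sigma$ according to $\bP$ and let $u=u^{\sigma,0}$. Independently, choose $q=(t,x)$ uniformly in $[L^2,2L^2]\times[0,L]$. We write $\E_L$ for the expectation over $\sigma$, $W$ and $q$. Let $\bP_L$ be the law of $\bar\sigma:=\tau_{(q,u(q))}\sigma$, the environment seen from the string.

\begin{itemize}
\item[(i)] \emph{The laws $\bP_L$ have uniformly integrable densities.} For a Borel set $\Gamma\subset\cS_K$ let
\[
E_\sigma=\{\bb\in[1,2]\times[0,1]\times[-A,A]:\tau_{\Theta_L\bb}\sigma\in\Gamma\}.
\]
By stationarity, $\bE|E_\sigma|=2A\,\bP(\Gamma)$. We apply Theorem~\ref{occ} and \eqref{mom} to the rescaled solution, whose coefficient is $\sigma_L$. This gives
\[
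\bP_L(\Gamma)\le\frac C{A^2}+\frac{C+2Ae^\alpha\bP(\Gamma)}\alpha\qquad\text{for all }A,\alpha>0 .
\]
Hence $\sup_L\bP_L(\Gamma)\to0$ as $\bP(\Gamma)\to0$. By the Dunford--Pettis theorem, along some sequence $L\to\infty$ the densities $d\bP_L/d\bP$ converge weakly in $L^1(\bP)$ to a probability density $Z$.

\item[(ii)] \emph{Averages of $a$ over large rectangles agree.} The functions $\gamma_L(q')=\E_L[a(q)a(q+q')]$ are defined on any given bounded set once $L$ is large. They are bounded, and they are equicontinuous by \eqref{mom} and the Lipschitz bound $K$. Passing to a further subsequence, we may assume that $\gamma_L\to\gamma$ locally uniformly.

Shifting $q$ by a bounded vector changes its law by $o(1)$ in total variation. Therefore $\E_L[a(q+q_1)a(q+q_2)]\to\gamma(q_2-q_1)$ locally uniformly. So $\gamma$ is continuous and positive definite, and it is the Fourier transform of a finite measure $\nu$ on $\R^2$.

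For a rectangle $B$ let $f_B(\xi)$ be the average of $e^{i\xi\cdot q'}$ over $q'\in B$. If all sides of $B$ and $B'$ have length at least $\ell$, then
\begin{align*}
\lim_L\E_L|a(q+B)-a(q+B')|^2&=\int|f_B-f_{B'}|^2\,d\nu\\
&\le4\int_{\xi\ne0}\min\Big(1,\frac C{\ell|\xi|}\Big)^2\nu(d\xi)=:\delta(\ell)^2 .
\end{align*}
By dominated convergence, $\delta(\ell)\to0$ as $\ell\to\infty$.

\item[(iii)] \emph{Convergence under $Z\,d\bP$.} Let $A\ge2$ and $\eta>0$, and take $\theta,\kappa$ from Lemma~\ref{supp}. For $L\ge\ell$, the average over the past $\mu=a(q+[-\ell^2,0]\times[0,\ell])$ is $\cF_t$-measurable, given $\sigma$ and $q$. Let $r\in\{\ell,\ell'\}$. By \eqref{scal} and Lemma~\ref{supp}, on the event $\{H_{q,r}\in\cK_A\}$ we have
\[
\sup_{g\in\cK_A}|m(\bar\sigma_r,g)-\mu|\le\eta+\kappa^{-1}\,\E\Big[\big|a\big(q+[\theta r^2,(1+\theta)r^2]\times[0,r]\big)-\mu\big|\,\Big|\,\cF_t\Big].
\]
We add the two inequalities and apply $\E_L$. The exceptional events are controlled by Lemma~\ref{prof}. Letting $L\to\infty$ and using (i) and (ii), we obtain
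\[
\bE\big[Z\,F^A_{\ell,\ell'}\big]\le2\eta+\frac{2\delta(\ell)}\kappa+\frac CA .
\]
Here $\eta$ is arbitrary and $F^A_{\ell,\ell'}$ increases with $A$. Hence $\sup_{\ell'\ge\ell}\bE[ZF^A_{\ell,\ell'}]\to0$ as $\ell\to\infty$, for every $A$.

\item[(iv)] \emph{Convergence under $\bP$.} Write $F=F^A_{\ell,\ell'}$. If $|\bb|\le R$ and $\ell\ge R^2$, then Lemma~\ref{shift} gives
\[
|F(\tau_\bb\sigma)-F(\sigma)|\le CA(R/\sqrt\ell)^{1/8}.
\]
Let $Z_R$ be the average of $Z\circ\tau_{-\bb}$ over $|\bb|\le R$. By stationarity,
\[
\bE F\le\Lambda^2\,\bE|Z_R-1|+\bE[Z_RF]\le\Lambda^2\,\bE|Z_R-1|+\bE[ZF]+CA(R/\sqrt\ell)^{1/8}.
\]
By the mean ergodic theorem, $Z_R\to1$ in $L^1(\bP)$. Letting $\ell\to\infty$ and then $R\to\infty$, we conclude that $\sup_{\ell'\ge\ell}\bE F^A_{\ell,\ell'}\to0$.
\end{itemize}

In particular, $m(\sigma_\ell,0)$ converges in $L^1(\bP)$. The limit is shift invariant by Lemma~\ref{shift}, so it is a constant $\chi$. Finally, $G_{\ell,A}(\sigma)\le F^A_{\ell,\ell'}(\sigma)+|m(\sigma_{\ell'},0)-\chi|$. We let $\ell'\to\infty$ and then $\ell\to\infty$.
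\end{proof}

\begin{thm}\label{main}
Let $\bP$ be a stationary ergodic environment and let $\chi$ be as in Proposition~\ref{chi}. There is a set $\cS_0\subset\cS_K$ with $\bP(\cS_0)=1$ such that the following holds for every $\sigma\in\cS_0$ and every $h\in\cX$. As $\eps\to0$, the solution $u^\eps$ of \eqref{macro} with $u^\eps(0,\cdot)=h$ converges in law in $C([0,\infty)\times\R)$ to the solution $U$ of \eqref{EW} with $U(0,\cdot)=h$.
\end{thm}

\begin{proof}
We use the multiparameter pointwise ergodic theorem, see \cite[Chapter 6]{Kre}. For bounded measurable $G$, the averages of $G(\tau_\bb\sigma)$ over an increasing family of boxes, all of whose sides tend to infinity, converge to $\bE G$ almost surely.

Let $\cS_0$ be the set of all $\sigma$ such that, for all $\ell,A\in\N$,
\begin{equation}\label{erg}
\lim_{L\to\infty}\frac1{4A^3}\int_{Q_A\times[-A,A]}G_{\ell,A}(\tau_{\Theta_L\bb}\sigma)\,d\bb=\bE G_{\ell,A}.
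\end{equation}
Then $\bP(\cS_0)=1$. Fix $\sigma\in\cS_0$ and $h\in\cX$. Put $L=\eps^{-2}$ and $u=u^\eps=u^{\sigma_L,h}$, so that $a(q)=\sigma_L(q,u(q))^2$. For $\ell\in\N$ let $r=\ell/L$ and
\[
B(q):=q+[0,r^2]\times[0,r],\qquad \beta(q):=\E[a(B(q))\,|\,\cF_t].
\]

\begin{itemize}
\item[(i)] We claim that, for every $T\ge1$,
\begin{equation}\label{claim}
\lim_{\ell\to\infty}\limsup_{L\to\infty}\int_{Q_T}\E|\beta(q)-\chi|\,dq=0 .
\end{equation}
By \eqref{scal}, $\beta(q)=m\big((\tau_{\Theta_L(q,u(q))}\sigma)_\ell,H_{q,r}\big)$. For an integer $A\ge T+1$ and $\eta>0$, let
\[
E_L=\{\bb\in Q_T\times[-A,A]:G_{\ell,A}(\tau_{\Theta_L\bb}\sigma)>\eta\}.
\]
Then $|\beta(q)-\chi|\le\eta$ unless $H_{q,r}\notin\cK_A$, or $|u(q)|>A$, or $(q,u(q))\in E_L$. By \eqref{erg}, $\limsup_L|E_L|\le4A^3\eta^{-1}\bE G_{\ell,A}$.

We estimate the three exceptional events by Lemma~\ref{prof} with Fatou's lemma, by \eqref{mom}, and by Theorem~\ref{occ}, respectively. This gives
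\[
\limsup_{L\to\infty}\int_{Q_T}\E|\beta(q)-\chi|\,dq\le\eta|Q_T|+\frac{C_{T,h}}A+\frac{\Lambda^2}\alpha\Big(C_T+\frac{4A^3e^\alpha}\eta\,\bE G_{\ell,A}\Big).
\]
Let $\ell\to\infty$, using Proposition~\ref{chi}. Then let $\alpha,A\to\infty$ and $\eta\to0$. This proves \eqref{claim}.

\item[(ii)] For every $\psi\in L^1((0,\infty)\times\R)$ we have
\begin{equation}\label{lln}
\lim_{L\to\infty}\E\Big|\int\psi(q)\,(a(q)-\chi)\,dq\Big|=0 .
\end{equation}
Since $a$ is bounded, we may assume that $\psi$ is continuous with compact support. Fix $\ell$. By the uniform continuity of $\psi$, replacing $a(q)$ by $a(B(q))$ changes the integral by a quantity that tends to zero uniformly as $L\to\infty$.

The variables $a(B(q))-\beta(q)$ and $a(B(q'))-\beta(q')$ are bounded, and they are orthogonal if $|t-t'|\ge r^2$. Hence
\[
\E\Big|\int\psi(q)\big(a(B(q))-\beta(q)\big)\,dq\Big|^2\le C_\psi r^2\longrightarrow0 .
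\]
Thus $a$ may be replaced by $\beta$, and \eqref{lln} follows from \eqref{claim}.

\item[(iii)] Let $k$ be a finite real linear combination of kernels $k_q$. Put $X=\int k(q)\,\sigma_L(q,u(q))\,W(dq)$. This is the terminal value of a continuous martingale with bounded bracket $\int k^2a\,dq$. Therefore
\[
\E\exp\Big(iX+\frac12\int k^2a\,dq\Big)=1 .
\]
By \eqref{lln} with $\psi=k^2$, we get $\E e^{iX}\to\exp(-\frac\chi2\int k^2dq)$.
\end{itemize}

In view of \eqref{mild}, step (iii) shows that the finite-dimensional distributions of $u^\eps$ converge to those of $U$. Tightness follows from \eqref{mom} and Kolmogorov's criterion.
\end{proof}

\begin{rem}
\begin{itemize}
\item[(i)] The case $h=0$ describes the large-time behaviour of \eqref{micro} with flat initial data. For almost every $\sigma$, the variable $t^{-1/4}u(t,x)$ converges in law to a centred normal variable with variance $\chi/\sqrt\pi$.
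\item[(ii)] In Example~\ref{ap} there is no exceptional set. Since $G_{\ell,A}$ is continuous, the function $\bb\mapsto G_{\ell,A}(\tau_\bb\sigma)$ is almost periodic. So \eqref{erg} holds for every $\sigma$ in the hull, and Theorem~\ref{main} applies to each periodic or almost periodic $\sigma\in\cS$.
\item[(iii)] The proof gives no rate of convergence. It is restricted to scalar equations because Lemma~\ref{lip} uses the order of $\R$. We do not know whether the theorem holds for systems.
\end{itemize}
\end{rem}

\appendix
\section{Proof of inequality (\ref{energy})}\label{AppA}
Let $s_j=j2^{-n}$. We write $M^q$ for the martingale $M$ attached to $q=(t,x)$; it is constant after time $t$. By monotone convergence, $\cE(q)$ is the increasing limit of
\[
\cE_n(q):=\sum_{j:\,s_j<t}\frac{\E(M^q_{s_{j+1}}-M^q_{s_j})^2}{t-s_j}.
\]
Put $d_j(q')=\E[a(q')|\cF_{s_{j+1}}]-\E[a(q')|\cF_{s_j}]$. Then $d_j(q')=0$ for $t'\le s_j$, and $\sum_j\E d_j(q')^2\le\Lambda^4$. Moreover,
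\[
M^q_{s_{j+1}}-M^q_{s_j}=\int_{\{t'>s_j\}}k_q(q')^2\,d_j(q')\,dq' .
\]
We have
\[
\int_{\{t'>s_j\}}k_q(q')^2(t'-s_j)^{-1/2}dq'=\int_{s_j}^t\frac{v'(t-t')}{\sqrt{t'-s_j}}\,dt'=\frac{\sqrt\pi}2\le1 .
\]
So the Cauchy--Schwarz inequality gives
\[
\E(M^q_{s_{j+1}}-M^q_{s_j})^2\le\int_{\{t'>s_j\}}k_q(q')^2\,(t'-s_j)^{1/2}\,\E d_j(q')^2\,dq' .
\]
For $0<r\le T$ we have $\int_{-T}^Tp_r(x-x')^2dx\le C_Tr^{-1/2}\omega(x')$. Hence, for $s_j<t'<T$,
\[
\int_{Q_T}k_q(q')^2\,\frac{(t'-s_j)^{1/2}}{t-s_j}\,dq\le C_T\,\omega(x')\int_{t'}^\infty\frac{(t'-s_j)^{1/2}}{(t-t')^{1/2}(t-s_j)}\,dt=\pi C_T\,\omega(x').
\]
Summing over $j$, we arrive at
\[
\int_{Q_T}\cE_n(q)\,dq\le\pi C_T\int_0^T\!\!\int_\R\omega(x')\sum_j\E d_j(q')^2\,dx'\,dt'\le2\pi C_T\,T\Lambda^4 .
\]
Letting $n\to\infty$ proves \eqref{energy}.

\section{The effective variance at small contrast}\label{AppB}
Let $\xi$ be standard normal and define
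\[
D(r,y):=\E|y+\sqrt r\,\xi|,\qquad c_*:=\frac12\int_0^\infty\!\!\int_\R p_r(y)^2e^{-D(r,y)/2}\,dy\,dr .
\]
Since $D(r,y)\ge D(r,0)=\sqrt2\,v(r)$, we have $0<c_*\le1/\sqrt2$.

\begin{prop}
Let $0<\delta<1$ and $\sigma(t,x,c)^2=1+\delta\cos c$. Then
\[
\Big|\chi-1+\frac{c_*}2\,\delta^2\Big|\le\delta^3 .
\]
\end{prop}

The arithmetic mean of $\sigma^2$ is $1$, and the harmonic mean is $\sqrt{1-\delta^2}=1-\frac12\delta^2+O(\delta^4)$. So $\chi$ lies strictly between them for small $\delta$. In the proof, each application of It\^o's formula inserts one more observation of the solution. Expansions of this kind are used by Han \cite{Han} to prove uniqueness in law.

\begin{proof}
Let $u=u^{\sigma,0}$. For real $k\in L^2((0,\infty)\times\R)$ put
\[
|k|^2_{s,t}=\int_s^t\!\!\int k^2\,dx'\,dt',\qquad X_t=\int_{\{t'\le t\}}k(q')\,\sigma(q',u(q'))\,W(dq'),\qquad \phi(k,t)=\E e^{iX_t}.
\]
We apply It\^o's formula to $s\mapsto\exp(iX_s-\frac12|k|^2_{s,t})$ and use $2\cos u=e^{iu}+e^{-iu}$. This gives
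\begin{equation}\label{duh}
\phi(k,t)=e^{-|k|^2_{0,t}/2}-\frac\delta4\sum_\pm\int_{\{t'<t\}}k(q')^2\,e^{-|k|^2_{t',t}/2}\,\phi(k\pm k_{q'},t')\,dq' .
\end{equation}
Since $\int_{\{t'<t\}}k(q')^2e^{-|k|^2_{t',t}/2}dq'\le2$ and $|\phi|\le1$, the last term is at most $\delta$ in modulus, for all $k$ and $t$. We insert this estimate into \eqref{duh} with $k=k_q$ and obtain
\[
\Big|\E e^{iu(q)}-e^{-v(t)/2}+\frac\delta4\sum_\pm\int k_q(q')^2\,e^{-|k_q\pm k_{q'}|^2_{0,t}/2}\,dq'\Big|\le\delta^2 .
\]

Now let $t\to\infty$. The integral with the plus sign is at most $v(t)e^{-v(t)/2}$, which tends to zero. For the minus sign fix $r=t-t'$ and $y=x-x'$. The quantity $|k_q-k_{q'}|^2_{0,t}$ is at least $v(r)$, and it increases to
\[
\int_0^\infty(p_s(0)-p_s(y))\,ds+\int_0^rp_s(y)\,ds=|y|+\int_0^rp_s(y)\,ds=D(r,y).
\]
By dominated convergence, the corresponding integral tends to $2c_*$. Thus
\[
\limsup_{t\to\infty}\Big|\E\cos u(t,0)+\frac{c_*}2\,\delta\Big|\le\delta^2 .
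\]
By Proposition~\ref{chi}, Lemma~\ref{shift} and periodicity, $\chi=\lim_{L\to\infty}m(\sigma_L,0)$. Since
\[
m(\sigma_L,0)=1+\delta L^{-2}\int_0^{L^2}\E\cos u(t,0)\,dt,
\]
the claim follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Alos} E. Al\`os, A decomposition formula for option prices in the Heston model and applications to option pricing approximation, \emph{Finance Stoch.} 16 (2012), 403--422.
\bibitem{DP} A. Debussche, J. Printems, Weak order for the discretization of the stochastic heat equation, \emph{Math. Comp.} 78 (2009), 845--863.
\bibitem{DGR} J.-D. Deuschel, X. Guo, A. F. Ram\'irez, Quenched invariance principle for random walk in time-dependent balanced random environment, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018), 363--384.
\bibitem{DG} A. Dunlap, C. Graham, Edwards--Wilkinson fluctuations in subcritical 2D stochastic heat equations, arXiv:2405.09520.
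\bibitem{Fre} M. I. Freidlin, Dirichlet's problem for an equation with periodic coefficients depending on a small parameter, \emph{Theory Probab. Appl.} 9 (1964), 121--125.
\bibitem{GL} Y. Gu, J. Li, Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher, arXiv:1911.01416.
\bibitem{GZ} X. Guo, O. Zeitouni, Quenched invariance principle for random walks in balanced random environment, \emph{Probab. Theory Related Fields} 152 (2012), 207--230.
\bibitem{Han} Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310.
\bibitem{Kre} U. Krengel, \emph{Ergodic Theorems}, de Gruyter, Berlin, 1985.
\bibitem{Kry} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, New York, 1980.
\bibitem{Law} G. F. Lawler, Weak convergence of a random walk in a random environment, \emph{Comm. Math. Phys.} 87 (1982), 81--87.
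\bibitem{LS} F. Lindner, R. L. Schilling, Weak order for the discretization of the stochastic heat equation driven by impulsive noise, \emph{Potential Anal.} 38 (2013), 345--379.
\bibitem{Mue} C. Mueller, Coupling and invariant measures for the heat equation with noise, \emph{Ann. Probab.} 21 (1993), 2189--2199.
\bibitem{PV} G. C. Papanicolaou, S. R. S. Varadhan, Diffusions with random coefficients, in: \emph{Statistics and Probability: Essays in Honor of C. R. Rao}, North-Holland, Amsterdam, 1982, 547--552.
\bibitem{Shi} T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, \emph{Canad. J. Math.} 46 (1994), 415--437.
\bibitem{Wal} J. B. Walsh, An introduction to stochastic partial differential equations, in: \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, Berlin, 1986, 265--439.
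\bibitem{Xu} L. Xu, A central limit theorem for stochastic heat equations in random environment, arXiv:1511.01615.
\end{thebibliography}
\end{document}
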